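\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gal}{\mathscr G}
\newcommand{\fund}{\mathcal F}
\newcommand{\bad}{\mathcal B}
\newcommand{\rr}{\mathfrak r}
\newcommand{\one}{\mathbf 1}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Geodesic planes in amenable covers]{Amenable covers of hyperbolic $3$-manifolds: rigidity and infinite volume equidistribution of geodesic planes}
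\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_0$ be a regular cover, with amenable deck group, of a closed hyperbolic $3$-manifold $M$. We prove that a geodesic plane in $M_0$ is dense unless it covers a closed surface in $M$. We also classify the $\PSL_2(\R)$-invariant Radon measures on the frame bundle of $M_0$, and we prove an equidistribution theorem for individual planes. The results apply to all Abelian covers, including the doubly degenerate manifolds which arise from fibrations over the circle.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathbb H^3$ be the hyperbolic $3$-space and $G=\PSL_2(\C)$ its group of orientation preserving isometries. The frame bundle of a hyperbolic manifold $\Gamma\backslash\mathbb H^3$ is the quotient $\Gamma\backslash G$, and the immersed geodesic planes are the projections of the orbits of $H=\PSL_2(\R)$. If the volume is finite, every orbit is closed or dense, by theorems of Ratner \cite{Rat2} and Shah \cite{Sha}, and every ergodic $H$-invariant probability measure is homogeneous \cite{Rat1}.

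It is a basic problem to decide which manifolds of infinite volume share this rigidity. McMullen, Mohammadi and Oh \cite{MMO1,MMO2} proved the closed-or-dense dichotomy in the interior of the core of a convex cocompact acylindrical manifold, and showed that it fails for some quasi-Fuchsian manifolds. Their work was extended by Benoist and Oh \cite{BO} and by Lee and Oh \cite{LO}. These results concern geometrically finite manifolds, and they rest on a strong recurrence property of unipotent flows. To our knowledge, the problem has remained open for the most classical geometrically infinite examples, the $\Z$-covers of closed manifolds fibring over the circle.

On regular covers, much more is known about horospherical subgroups, and for these the naive form of rigidity is false. Abelian covers carry continuous families of invariant Radon measures, constructed by Babillot and Ledrappier \cite{BL} and classified in \cite{Sar,OP,LL}. They also contain orbits which are neither closed nor dense, see \cite{FLM}. In this paper we show that $H$ behaves differently. Both the topological and the measure rigidity hold on every regular cover of a closed hyperbolic $3$-manifold with amenable deck group (Theorems~\ref{thm:A} and~\ref{thm:B}).

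Our starting point is the method by which Flaminio and Ravotti \cite{FR} obtained mixing asymptotics for horocycle flows on Abelian covers of surfaces. A cover of this kind has no spectral gap. They split its $L^2$ space into representations far from the trivial one, which obey uniform bounds, and complementary series close to it, which are analysed through the Casimir equation and give the main term. We apply this splitting to representations of $G$ restricted to $H$. It describes correlations, whereas rigidity concerns every single orbit. We pass from the former to the latter by means of an equidistribution theorem in the compact base. Its error is exponentially small, while amenability makes the main term decay subexponentially.

For arithmetic lattices, equidistribution in the base with such an error is due to Lindenstrauss, Mohammadi and Wang \cite{LMW}. We prove the version we need for all co-compact lattices (Theorem~\ref{thm:base}). We follow their general plan, but we replace the dimension bootstrap by a direct use of the decoupling theorem of Bourgain and Demeter \cite{BD}. For non-arithmetic lattices we also use a theorem of Solan \cite{Sol}.

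\subsection{Amenable covers of closed hyperbolic $3$-manifolds}

Throughout the paper, $\Gamma$ is a torsion-free co-compact lattice in $G$, and $\Gamma_0$ is a normal subgroup such that $\Gal=\Gamma/\Gamma_0$ is amenable. We set
\[
M=\Gamma\backslash\mathbb H^3,\quad M_0=\Gamma_0\backslash\mathbb H^3,\quad X=\Gamma\backslash G,\quad X_0=\Gamma_0\backslash G,
\]
and we call $p\colon X_0\to X$ the covering map. The Haar measure $m$ is normalised by $m(X)=1$, and its lift to $X_0$ is also denoted by $m$.

Let $K=\operatorname{PSU}(2)$, $K_H=K\cap H$ and $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. We give $G$ the left-invariant metric defined by the Hilbert--Schmidt norm on its Lie algebra, and we write $|g|=d(e,g)$. The volume of an $H$-orbit $Y$, for a fixed Haar measure on $H$, is denoted by $\vol(Y)$.

\subsection{Orbit closures and invariant measures}

If $Y\subset X$ is a compact $H$-orbit, the connected components of $p^{-1}(Y)$ are closed $H$-orbits in $X_0$. Our first two results say that these are the only exceptional orbits.

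\begin{bigthm}\label{thm:A}
Let $x\in X_0$. If $p(x)H$ is not compact, then $xH$ is dense in $X_0$. In particular, a geodesic plane in $M_0$ is either dense, or it is closed and covers a closed immersed surface in $M$.
\end{bigthm}

\begin{bigthm}\label{thm:B}
Every ergodic $H$-invariant Radon measure on $X_0$ is proportional either to $m$, or to the invariant measure on a closed orbit which covers a compact orbit in $X$.
\end{bigthm}

For example, suppose that $M$ fibres over the circle and that $\Gamma_0$ is the fundamental group of the fibre, a doubly degenerate surface group. Then the $\Gamma_0$-orbit of a round circle in $\partial\mathbb H^3$ is dense in the space of circles, unless its stabiliser in $\Gamma$ is a co-compact Fuchsian group.

\begin{remark}
Some assumption on $\Gal$ is necessary, as both theorems fail for $\Gamma_0=\{e\}$. We do not treat bases with cusps, nor degenerate manifolds which cover no closed manifold.
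\end{remark}

\subsection{Infinite volume equidistribution}

Let $\mu_0$ be a smooth, compactly supported, bi-$K_H$-invariant probability density on $H$, and let $\mu=\mu_0*\mu_0$. Both are symmetric. The operator
\[
Pf(x)=\int_H f(xh)\diff\mu(h)
\]
describes an isotropic random walk along the plane through $x$. Let $\widehat\mu(\lambda)$ be the scalar by which $P$ acts on $\lambda$-eigenfunctions of the Laplacian of $\mathbb H^2$, and put $b=-\widehat\mu'(0)>0$.

We call $x\in X_0$ \emph{Diophantine} if there are $c,A>0$ such that $d(p(x),Y)\ge c\vol(Y)^{-A}$ for all compact $H$-orbits $Y\subset X$. If $\Gamma$ is not arithmetic, there are finitely many compact orbits \cite{BFMS,MM}, so the condition just says that $p(x)H$ is not compact.

\begin{bigthm}\label{thm:C}
There are positive numbers $\rho_n$, with $\rho_{n+1}/\rho_n\to1$, such that
\[
\lim_{n\to\infty}\rho_n^{-1}P^nf(x)=\int_{X_0}f\diff m
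\]
for every Diophantine $x\in X_0$ and every $f\in\mathscr C_c(X_0)$. If $\Gal\simeq\Z^d$, then
\[
\rho_n\sim\Big(\frac{\vol(M)}{2\pi b\,n}\Big)^{d/2}\det\big(\langle\omega_i,\omega_j\rangle_{L^2(M)}\big)^{-1/2},
\]
where the harmonic one-forms $\omega_1,\dots,\omega_d$ represent a basis of $\operatorname{Hom}(\Gal,\Z)\subset H^1(M,\Z)$.
\end{bigthm}

\subsection{Outline of the paper}

In Section~\ref{sec:rep} we show that vectors at the top of the spectrum of $P$ are almost $G$-invariant, uniformly over all unitary representations. Section~\ref{sec:base} proves equidistribution in $X$. In Section~\ref{sec:cover} we combine the two, and we obtain a ratio limit theorem on $X_0$ which is uniform over an open set of starting points. Moreover, the theorem still holds if the walk is required to end in the same open set. This allows us to iterate it, and to exchange its two endpoints. In Section~\ref{sec:proofs} we deduce Theorem~\ref{thm:C}; iteration then gives Theorem~\ref{thm:A}, and symmetry gives Theorem~\ref{thm:B}.

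The letters $c,C$ stand for positive constants which may change from line to line. The norm $\|\cdot\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\section{Representations close to the trivial one}\label{sec:rep}

\subsection{Restriction to $H$}

Let $\pi$ be a unitary representation of $G$; we write $P$ also for $\pi(\mu)$. Let $E_1,E_2,E_3$ generate the unit speed translations along three orthogonal axes through the point fixed by $K$, with $E_1,E_2$ in the Lie algebra $\mathfrak h$ of $H$. On $K_H$-fixed vectors, $\Delta_H=-E_1^2-E_2^2$ is the Casimir operator of $H$, and $P=\widehat\mu(\Delta_H)$. On their orthogonal complement, $P=0$. The function $\widehat\mu\colon[0,\infty)\to[0,1]$ is continuous, vanishes at infinity, and equals $1$ only at $0$. In particular $0\le P\le1$.

A non-trivial irreducible unitary representation of $G$ is either tempered, or a complementary series $\pi_\sigma$, with $0<\sigma<1$ and Casimir eigenvalue $\lambda=1-\sigma^2$. The latter has a $K$-fixed unit vector $e_0$, and
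\begin{equation}\label{eq:spherical}
\langle\pi_\sigma(a_t)e_0,e_0\rangle=\frac{\sinh\sigma t}{\sigma\sinh t}.
\end{equation}
The restriction of $\pi_\sigma$ to $H$ is well understood, see \cite{Muk,SV}. We give a short proof of what we use.

\begin{lemma}\label{lem:restriction}
If $\pi$ is irreducible and tempered, or if $\pi=\pi_\sigma$ with $\sigma\le1/2$, then $\Delta_H\ge1/4$. If $\pi=\pi_\sigma$ with $\sigma>1/2$, the spectrum of $\Delta_H$ below $1/4$ consists of the simple eigenvalue $\sigma(1-\sigma)$, and a unit eigenvector $v$ satisfies
\[
\|v-\langle v,e_0\rangle e_0\|\le4\sqrt\lambda .
\]
\end{lemma}

\begin{proof}
Set $\sigma=0$ in the tempered case. If $v$ is $K$-finite and $K_H$-fixed, then $\langle\pi(a_t)v,v\rangle=O((1+t)e^{-(1-\sigma)t})$. This coefficient is the integral of the spherical functions of $\mathbb H^2$ against the spectral measure of $v$ for $\Delta_H$. The spherical function of eigenvalue $s(1-s)$, for $1/2<s\le1$, lies between $e^{-(1-s)t}$ and $C_se^{-(1-s)t}$. Those of eigenvalue at least $1/4$ are $O((1+t)e^{-t/2})$. Hence $\Delta_H\ge s(1-s)$ with $s=\max(\sigma,1/2)$. For $\sigma>1/2$, the same comparison and \eqref{eq:spherical} show that the bottom of the spectrum is exactly $\sigma(1-\sigma)$.

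Let $\sigma>1/2$. The $K_H$-fixed vectors have an orthonormal basis $(e_n)_{n\ge0}$, with $e_n$ in the $K$-type of dimension $2n+1$. The classical formulas for the Lorentz group \cite{Nai} give
\[
E_3e_n=c_{n+1}e_{n+1}-c_ne_{n-1},\qquad c_n^2=\frac{n^2(n^2-\sigma^2)}{4n^2-1}.
\]
By the Casimir equation, a finite sum $v=\sum v_ne_n$ satisfies
\[
q(v):=\langle\Delta_Hv,v\rangle=\sum_n\big(\lambda+n(n+1)\big)|v_n|^2-\|E_3v\|^2 .
\]
For $n\ge1$ we have $4c_n^2\le n^2+\frac14-\sigma^2$, so that
\[
2(c_n^2+c_{n+1}^2)\le\lambda+n(n+1)-\tfrac14 .
\]
Therefore $q(v)\ge\frac14\|v\|^2$ if $v_0=0$. Since $K$-finite vectors form a core, this holds for all $v\perp e_0$ in the domain of $q$. By the min-max principle, the spectral subspace below $1/4$ is one-dimensional. Finally, $q(e_0)\le\lambda$, and the unit eigenvector has $q(v)=\sigma(1-\sigma)\le\lambda$. Thus $\frac12\|v-v_0e_0\|\le q(v-v_0e_0)^{1/2}\le2\sqrt\lambda$.
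\end{proof}

\subsection{A uniform Mautner phenomenon}

\begin{proposition}\label{prop:mautner}
For every $\eta>0$ and every compact set $Q\subset G$ there is $\varepsilon>0$ such that, in every unitary representation $\pi$ of $G$,
\[
\big\|(\pi(g)-1)\,\one_{[1-\varepsilon,1]}(P)\big\|\le\eta\qquad\text{for all }g\in Q .
\]
\end{proposition}

\begin{proof}
By direct integral decomposition we may assume that $\pi$ is irreducible and non-trivial. By Lemma~\ref{lem:restriction}, for small $\varepsilon$ the projection vanishes unless $\pi=\pi_\sigma$ with $\sigma\ge\sigma(\varepsilon)$, where $\sigma(\varepsilon)\to1$ as $\varepsilon\to0$. In that case its range is spanned by a unit vector within $4\sqrt\lambda$ of a multiple of $e_0$. By \eqref{eq:spherical}, $\|\pi_\sigma(g)e_0-e_0\|\to0$ as $\sigma\to1$, uniformly on $Q$.
\end{proof}

Since $X$ is compact, the functions of mean zero in $L^2(X)$ contain no almost $G$-invariant vectors. Hence $P$ has norm less than $1$ on them. Interpolating with $L^\infty$, we get
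\begin{equation}\label{eq:L6}
\|P^nf-m(f)\|_{L^6(X)}\le Ce^{-cn}\|f\|_{L^6(X)} .
\end{equation}

\section{Equidistribution in the compact quotient}\label{sec:base}

The Lie algebra of $G$ is $\mathfrak h\oplus\rr$, with $\rr=i\mathfrak h$. We identify $\rr$ with the Euclidean space $\R^3$ in such a way that $\Ad(H)$ preserves the form $-w_0^2+w_1^2+w_2^2$. The elements $k_\theta$ of $K_H$ act by rotations about the axis of the light cone, and $\diff\theta$ will denote the normalised measure on the circle. The map $\Ad(a_t)$ is symmetric, with eigenvalues $e^t,1,e^{-t}$, and the eigenvectors for $e^{\pm t}$ lie on the cone.

\subsection{Compact orbits}

Fix $r_*>0$ so small that $(w,h)\mapsto x\exp(w)h$ is an embedding of $\{w\in\rr:|w|<r_*\}\times\{h\in H:|h|<r_*\}$ for every $x\in X$. If $Y$ is a finite union of compact $H$-orbits, define the Margulis function
\[
u_Y(x)=\sum_{w\in\rr,\ |w|<r_*,\ x\exp(w)\in Y}|w|^{-\beta}\ \in[0,\infty].
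\]
The sum has at most $C\vol(Y)$ terms. Let $Y_j$ be the union of the compact orbits of volume at most $e^j$, and let $u_j=u_{Y_j}$. The next lemma is of a standard type; compare \cite{MO}.

\begin{lemma}\label{lem:margulis}
There are $\beta,\tau\in(0,1)$ and $D\ge1$ such that each $Y_j$ is a finite union of orbits, $\vol(Y_j)\le Ce^{Dj}$, and
\begin{equation}\label{eq:drift}
P^nu_j\le\tau^nu_j+Ce^{Dj}\qquad\text{for all }n,j\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
For $w\ne0$, consider $\log|\Ad(h)^{-1}w|$ as a function on $H/K_H=\mathbb H^2$. Up to an additive constant, it is either a Busemann function or $\frac12\log\cosh2r$, where $r$ is the distance to a point or to a geodesic. In all cases it is strictly subharmonic. By compactness of the unit sphere, for small $\beta$ there is $\tau<1$ with
\[
\int|\Ad(h)^{-1}w|^{-\beta}\diff\mu(h)\le\tau|w|^{-\beta}.
\]
For $h\in\supp\mu$, every sufficiently short vector occurring in $u_Y(xh)$ is of the form $\Ad(h)^{-1}w$, with $w$ occurring in $u_Y(x)$. The other vectors contribute at most $C\vol(Y)$. Hence $Pu_Y\le\tau u_Y+C\vol(Y)$.

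On $Y$ itself, the same inequality holds for the bounded function obtained by omitting the term $w=0$. Its integral over $Y$ is therefore at most $C\vol(Y)^2$. A short vector at a point of $Y$ persists, with comparable length, on an $H$-ball of fixed radius. So all non-zero vectors which occur satisfy $|w|^{-\beta}\le C\vol(Y)^2$. Applying this to a union of two orbits, we see that distinct orbits in $Y_j$ are at distance at least $ce^{-2j/\beta}$. As $\dim X=6$, there are at most $Ce^{12j/\beta}$ of them, and we can take $D=1+12/\beta$.
\end{proof}

From now on we fix any $A\ge(D+1)/\beta$, on which constants may depend, and we set
\[
\bad_j=\{x\in X:d(x,Y_j)\le e^{-Aj}\}.
\]
This set is empty if $Y_j$ is. For every $L\ge1$ and all large $j$,
\begin{equation}\label{eq:ulower}
u_j(x)\ge c_Le^{(D+1)j}\qquad\text{if }d(x,Y_j)\le Le^{-Aj}.
\end{equation}
Outside $\bad_j$ we have $u_i\le u_j\le Ce^{(D+A)j}$ for $i\le j$. By \eqref{eq:drift} and \eqref{eq:ulower}, there is $C_1$ such that
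\begin{equation}\label{eq:avoid}
P^n\one_{\bad_i}(x)\le Ce^{-i}\qquad\text{if }x\notin\bad_j,\ i\le j,\ n\ge C_1j .
\end{equation}
The rest of this section is occupied by the proof of the following result.

\begin{theorem}\label{thm:base}
There is $C_2\ge C_1$ such that, if $x\notin\bad_j$ and $n\ge C_2j$, then every Lipschitz function $f$ on $X$ satisfies
\[
|P^nf(x)-m(f)|\le Ce^{-cj}\|f\|_{\Lip}.
\]
\end{theorem}

\subsection{Non-concentration}

The orbit of $z=\Gamma g$ is isomorphic to $\Lambda_z\backslash H$, where $\Lambda_z=H\cap g^{-1}\Gamma g$. We use the following known results.
\begin{enumerate}
\item If $\Gamma$ is not arithmetic, there are finitely many compact $H$-orbits \cite{BFMS,MM}. Moreover, there is $\varepsilon_\Gamma>0$ such that every $\Lambda_z$ which is not a lattice in $H$ has critical exponent at most $1-\varepsilon_\Gamma$ \cite{Sol}.
\item If $\Gamma$ is arithmetic, every non-elementary $\Lambda_z$ is an arithmetic lattice in $H$ \cite[\S9.5]{MR}. If $\Gamma$ is a congruence group, such a $\Lambda_z$ contains a congruence group, so the first positive eigenvalue of $\Lambda_z\backslash\mathbb H^2$ is at least $3/16$ \cite{GJ,JL}.
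\end{enumerate}

\begin{lemma}\label{lem:return}
For all $z\in X$ and $\ell\ge2$, the law after $\ell$ steps of the walk started at $z$ has density at most $C(\vol(zH)^{-1}+e^{-c\ell})$ on $\Lambda_z\backslash H$.
\end{lemma}

\begin{proof}
The one-step densities $q(z,\cdot)$ are uniformly bounded in $L^2(\Lambda_z\backslash H)$, because $X$ is compact. The density at $z'$ after $\ell$ steps is $\langle P^{\ell-2}q(z,\cdot),q(z',\cdot)\rangle$. So it suffices to bound the Laplacian of $\Lambda_z\backslash\mathbb H^2$ from below, uniformly in $z$, on the complement of the constants (on all of $L^2$ if the area is infinite).

If $\Lambda_z$ is not a lattice, its critical exponent $\delta$ is bounded away from $1$ by (1) and (2). The bottom of the spectrum is $s(1-s)$, with $s=\max(\delta,1/2)$ \cite{Sul}, which gives the bound. If $\Lambda_z$ is a lattice, (1) and (2) give the bound when $\Gamma$ is non-arithmetic or a congruence group. Finally, when $\Gamma$ is replaced by a commensurable group, the supremum of the density and the volume change by bounded factors. This covers all arithmetic groups.
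\end{proof}

The proof of the next lemma is a closing argument, in the manner of \cite{EMV,LM}.

\begin{lemma}\label{lem:closing}
Let $r_i=e^{-2Ai}$. There are $\alpha>0$ and integers $0\le\ell_i\le i$ such that
\[
P^{\ell_i}\one_{B(z,r_i)}(y)\le Cr_i^{3+\alpha}\qquad\text{for all }z\in X,\ y\notin\bad_i .
\]
\end{lemma}

\begin{proof}
We may assume that $i$ is large. Write $r=r_i$ and $\ell=\lfloor c_1i\rfloor$, where $c_1$ is a small constant, and put $\ell_i=\ell+1$. Since $\mu$ has bounded density, $P\one_{B(z,r)}$ is at most $Cr^3$, and it vanishes outside $B(z,r)\supp\mu$. It is thus enough to prove that $\mu^{*\ell}(E)\le Ce^{-ci}$, where
\[
E=\{h\in\supp\mu^{*\ell}:yh\in B(z,r)\supp\mu\}.
\]

Write $y=\Gamma g$ and $z=\Gamma g_1$, with $g,g_1$ in a fixed compact set. For $h\in E$ choose $\gamma_h\in\Gamma$ with $\gamma_hgh\in B(g_1,r)\supp\mu$. The word length of $\gamma_h$ is $O(\ell)$. Let $G$ act on $\R^{3,1}$, so that $H$ is the stabiliser of a unit spacelike vector $v_0$, and put $v=gv_0$. Then $\gamma_hv=g_1v_0+O(r)$. Fixing $h_0\in E$, we obtain
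\[
|\gamma v-v|\le e^{C\ell}r\qquad\text{for all }\gamma=\gamma_{h_0}^{-1}\gamma_h,\ h\in E .
\]

By rigidity, in a suitable basis of $\R^{3,1}$ the matrices of $\Gamma$ have entries in a number field \cite[Ch.~3]{MR}. Consider the linear system $(\gamma-1)\xi=0$, with $\gamma$ as above. Its minors are algebraic numbers whose denominators and conjugates are bounded by $e^{C\ell}$. Taking norms, we see that the non-zero minors have absolute value at least $e^{-C\ell}$. Cramer's rule, applied to a maximal independent set of rows, gives an exact solution within $e^{C\ell}r$ of $v$. If $c_1$ is small, this solution is spacelike, and after normalisation it equals $g'v_0$ with $d(g,g')\le r^{1/2}=e^{-Ai}$. As $y\notin\bad_i$, the point $y'=\Gamma g'$ satisfies $\vol(y'H)>e^i$.

For $h\in E$, the element $g'^{-1}\gamma g'$ belongs to $\Lambda_{y'}$. Moreover $d(\gamma gh,gh_0)=O(1)$, and $d(gh,g'h)\le e^{C\ell}r^{1/2}\le1$ if $c_1$ is small. Therefore $d(g'^{-1}\gamma g'h,h_0)=O(1)$. The image of $E$ in $\Lambda_{y'}\backslash H$ is then contained in a ball of bounded radius, and Lemma~\ref{lem:return} gives $\mu^{*\ell}(E)\le C(e^{-i}+e^{-c\ell})$.
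\end{proof}

\subsection{A decoupling estimate}

We write $\|\cdot\|_6$ for $L^6$ norms. For a function $f$ on $X$, define
\[
[f]=\sup_{g\ne e}|g|^{-1/2}\|f(\cdot\,g)-f\|_6,\qquad\|f\|_*=\|f\|_6+[f].
\]
We will show that this norm grows subexponentially under $P$.

The decoupling theorem for the cone \cite[Theorem~1.2]{BD} is the following statement. Divide the $\delta$-neighbourhood of the truncated light cone in $\R^3$ into sectors $I$ of angle $\delta^{1/2}$. If each $f_I$ has Fourier support in $I$, then
\[
\Big\|\sum_If_I\Big\|_6\le C_\varepsilon\delta^{-\varepsilon}\Big(\sum_I\|f_I\|_6^2\Big)^{1/2}\qquad\text{for every }\varepsilon>0 .
\]
Our use of it is close to its use for restricted projections in \cite{GGW}.

\begin{lemma}\label{lem:planks}
Let $N=e^t\ge1$, and let $\mathcal E_\theta$ be the image of the unit ball of $\rr$ under $\Ad(k_\theta a_{-t})$. Suppose that $\phi_\theta\in L^6(\rr)$ has Fourier support in $R\,\mathcal E_\theta$, for some $R>0$, and let $\phi=\int\phi_\theta\diff\theta$. Then, for all $w'\in\rr$,
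\[
\|\phi(\cdot+w')-\phi\|_6\le C_\varepsilon N^\varepsilon(R|w'|)^{1/2}\Big(\int\|\phi_\theta\|_6^6\diff\theta\Big)^{1/6}.
\]
\end{lemma}

\begin{proof}
By scaling, we may assume that $R=1$ and that the last factor equals $1$. Use a smooth dyadic partition of unity in frequency to split $\phi_\theta$ into $O(1+\log N)$ pieces $\phi_\theta^T$. Here $\phi^T_\theta$ has frequencies $|\xi|\asymp T$, except that the first piece contains all bounded frequencies. On the piece of index $T$, the difference operator has norm $O(\min(1,T|w'|))=O((T|w'|)^{1/2})$. So we have to show that
\[
\Big\|\int\phi_\theta^T\diff\theta\Big\|_6\le C_\varepsilon T^{-1/2+\varepsilon}.
\]

This is trivial for bounded $T$. For large $T$ we separate the two nappes of the cone by smooth multipliers. The invariant quadratic form is at most $1$ in absolute value on $\mathcal E_\theta$, so the frequencies of $\phi^T_\theta$ lie within $O(1/T)$ of the cone. They also lie within $O(1)$ of the long axis of $\mathcal E_\theta$, which is a line on the cone. Divide the circle into arcs $I$ of length about $1/T$. After rescaling by $1/T$, the Fourier support of $\int_I\phi^T_\theta\diff\theta$ lies in $O(1)$ sectors adjacent to $I$, with $\delta\asymp T^{-2}$. Decoupling and the Cauchy--Schwarz inequality bound the left-hand side by
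\[
C_\varepsilon T^\varepsilon\Big(\sum_I|I|\int_I\|\phi_\theta\|_6^2\diff\theta\Big)^{1/2}\le C_\varepsilon T^{-1/2+\varepsilon}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:holder}
For every $\varepsilon>0$ we have $\|P^nf\|_*\le C_\varepsilon e^{\varepsilon n}\|f\|_*$.
\end{proposition}

\begin{proof}
Assume that $\|f\|_*\le1$. Let $t\ge0$, $N=e^t$ and $f_t(x)=\int f(xk_\theta a_t)\diff\theta$. We claim that
\begin{equation}\label{eq:claim}
\|f_t(\cdot\exp w')-f_t\|_6\le C_\varepsilon N^\varepsilon|w'|^{1/2}\qquad\text{for }w'\in\rr,\ |w'|\le N^{-4}.
\end{equation}

Fix $\chi\in\mathscr C_c^\infty(\rr)$ equal to $1$ for $|w|\le2$, and put $F(x,w)=\chi(w)f(x\exp w)$. As a map from $\rr$ to $L^6(X)$, the function $F$ has bounded $\frac12$-H\"older norm. Its Littlewood--Paley decomposition $F=\sum_{j\ge0}F_j$ in the variable $w$, where $F_j$ has frequencies $|\xi|\le2^j$, therefore satisfies
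\begin{equation}\label{eq:LP}
\|F_j(\cdot,w)\|_6\le C2^{-j/2},\qquad\|\nabla_wF_j(\cdot,w)\|_6\le C2^{j/2}
\end{equation}
for every $w$. Let $L_\theta=\Ad(k_\theta a_t)^{-1}$ and
\[
G_j(x,w)=\int F_j(xk_\theta a_t,L_\theta w)\diff\theta .
\]
Then $f_t(x\exp w)=\sum_jG_j(x,w)$ for $|w|\le2/N$.

Let $|w|\le1/N$. We have $\exp w\exp w'=\exp(w+w')g$ with $|g|\le C|w||w'|$. Conjugation by $k_\theta a_t$ expands distances by at most $N$, so $\|f_t(\cdot\,g)-f_t\|_6\le C|w'|^{1/2}$. By invariance of $m$,
\[
\|f_t(\cdot\exp w')-f_t\|_6\le C|w'|^{1/2}+\sum_j\|G_j(\cdot,w+w')-G_j(\cdot,w)\|_6 .
\]
By the first bound in \eqref{eq:LP}, the terms with $2^j|w'|\ge1$ add up to $O(|w'|^{1/2})$. By the second, each term is at most $CN|w'|2^{j/2}$, so those with $2^j|w'|\le N^{-2}$ also add up to $O(|w'|^{1/2})$.

There remain $O(1+\log N)$ terms, all with $2^j\ge N^2$. We estimate their $L^6$ mean over the ball $|w|\le1/N$. Fix a Schwartz function $\psi$, with Fourier support in the unit ball and $|\psi|\ge1$ on the unit ball. For fixed $x$, the function
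\[
\phi_\theta(w)=\psi(Nw)F_j(xk_\theta a_t,L_\theta w)
\]
has Fourier support in $2^j\mathcal E_\theta+B(0,N)\subset2^{j+1}\mathcal E_\theta$. Apply Lemma~\ref{lem:planks}, integrate the sixth power over $x$, and use \eqref{eq:LP}. We find that
\[
\psi(N(w+w'))G_j(x,w+w')-\psi(Nw)G_j(x,w)
\]
has norm at most $C_\varepsilon N^\varepsilon|w'|^{1/2}$ in $L^6(\diff m\otimes N^3\diff w)$. Replacing $\psi(N(w+w'))$ with $\psi(Nw)$ costs $O(N|w'|)=O(|w'|^{1/2})$. This proves \eqref{eq:claim}.

For $|w'|>N^{-4}$, the left-hand side of \eqref{eq:claim} is at most $2N^2\|f\|_6|w'|^{1/2}$. Now $P^nf$ is an average of the functions $\bar f_t$ with $t\le Cn$, where $\bar f$ is the $K_H$-average of $f$, and $\|\bar f\|_*\le\|f\|_*$. Since $\mu$ is smooth, $\|P^nf(\cdot\,h)-P^nf\|_6\le C|h|\,\|f\|_6$ for $h\in H$. Every small $g\in G$ is a product $\exp(w')h$ with $|w'|,|h|\le C|g|$. Altogether, for every $\varepsilon>0$ and every $f$,
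\[
\|P^nf\|_*\le C_\varepsilon e^{\varepsilon n/2}\|f\|_*+e^{Cn}\|f\|_6 .
\]
We fix $n$ with $C_\varepsilon\le e^{\varepsilon n/2}$ and iterate this inequality, using that $P$ is a contraction of $L^6$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:base}}

We may assume that $j$ is large, $m(f)=0$ and $\|f\|_{\Lip}\le1$. Let $\ell=\lfloor c_2j\rfloor$, with $c_2\le1$ so small that $F=P^\ell f$ has Lipschitz constant at most $e^j$. Let $\nu$ be the law of the walk started at $x$ after $n-\ell$ steps, so that $P^nf(x)=\nu(F)$. Take $C_2=C_1+2$. For each $i\le j$, we split the walk according to whether it avoids $\bad_i$ at time $n-\ell-\ell_i$. By Lemma~\ref{lem:closing} and \eqref{eq:avoid}, this gives $\nu=\nu_i+\nu_i'$, where
\[
\sup_z\nu_i(B(z,r_i))\le Cr_i^{3+\alpha},\qquad\nu_i'(X)\le Ce^{-i}.
\]

Let $\mathcal M_i$ be the operator of averaging over balls of radius $r_i$, and let $i_0=\lfloor c_3j\rfloor$. We have $|F-\mathcal M_jF|\le e^{-j}$. By \eqref{eq:L6}, if $c_3$ is small enough, we also have $|\mathcal M_{i_0}F|\le Cr_{i_0}^{-1}\|F\|_6\le Ce^{-cj}$.

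For $i_0<i\le j$, let $\Theta_i(z)$ be the mean of $|F(zg)-F(z)|^6$ over $|g|\le2r_{i-1}$. Then $m(\Theta_i)\le Cr_i^3[F]^6$, and Jensen's inequality gives $|\mathcal M_iF-\mathcal M_{i-1}F|^6\le C\mathcal M_i\Theta_i$. The measure $\nu_i\circ\mathcal M_i$ has density at most $Cr_i^{\alpha-3}$. Hence, by Proposition~\ref{prop:holder},
\[
\nu\big(|\mathcal M_iF-\mathcal M_{i-1}F|\big)\le Ce^{-i}+Cr_i^{\alpha/6}[F]\le Ce^{-i}+C_\varepsilon r_i^{\alpha/6}e^{\varepsilon j}.
\]
Choosing $\varepsilon$ small in terms of $\alpha c_3$ and summing over $i$, we obtain $|\nu(F)|\le Ce^{-cj}$.\qed

\section{Harmonic analysis on amenable covers}\label{sec:cover}

In this section functions are real-valued. We fix a relatively compact fundamental domain $\fund\subset X_0$ for $\Gal$, and we write $\mathcal H=L^2(X_0)$.

\subsection{Flat bundles and smoothing}

Let $V$ be a Hilbert space on which $\Gal$ acts by linear isometries. A \emph{section} is a $\Gal$-equivariant map $\Psi\colon X_0\to V$. Its pointwise norm is a function on $X$. The square integrable sections form a space $L^2(X;V)$, on which $G$ acts isometrically by right translations. For example, $\mathcal H=L^2(X;\ell^2(\Gal))$.

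Let $S$ be the convolution by a fixed smooth, compactly supported probability density on $G$. It is bounded from $L^2$ sections to Lipschitz sections. By Proposition~\ref{prop:mautner}, we can fix $\varepsilon_0\in(0,1)$ so that $\Pi=\one_{[1-\varepsilon_0,1]}(P)$ satisfies $\|(S-1)\Pi\|\le1/2$ in every representation. Then $\Pi S\Pi$ is invertible on the range of $\Pi$, and we define
\[
R=(\Pi S\Pi)^{-1}\Pi,\qquad J=SR .
\]
The operators $J$ and $[P,J]=PJ-JP$ are bounded from $L^2$ sections to Lipschitz sections, and
\begin{equation}\label{eq:J}
J\Pi=J,\qquad\Pi J=\Pi,\qquad\Pi[P,J]=0 .
\end{equation}

Put $j(k)=\lfloor k/(C_2+1)\rfloor$. The next lemma converts an $L^2$ estimate into a pointwise one, by an argument in the spirit of Venkatesh \cite{Ven}.

\begin{lemma}\label{lem:pointwise}
There is $\kappa>0$ such that, if $\Psi$ is a Lipschitz section with $\Pi\Psi=0$ and if $p(x)\notin\bad_{j(k)}$, then
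\[
\|P^k\Psi(x)\|\le Ce^{-\kappa k}\|\Psi\|_{\Lip}.
\]
\end{lemma}

\begin{proof}
Normalise $\|\Psi\|_{\Lip}=1$ and let $\ell\le j(k)$. The function $\phi=\|P^\ell\Psi(\cdot)\|$ on $X$ satisfies $m(\phi)\le(1-\varepsilon_0)^\ell$ and $\|\phi\|_{\Lip}\le e^{C\ell}$. By Theorem~\ref{thm:base},
\[
\|P^k\Psi(x)\|\le P^{k-\ell}\phi(p(x))\le(1-\varepsilon_0)^\ell+Ce^{C\ell-cj(k)}.
\]
We take for $\ell$ a small multiple of $j(k)$.
\end{proof}

\subsection{The spectrum around one}

Consider the operators $T$ on $\mathcal H$ which have a kernel invariant under the diagonal action of $\Gal$, with
\[
\|T\|_\Gal^2:=\int_\fund\int_{X_0}|T(x,y)|^2\diff m(y)\diff m(x)<\infty .
\]
This is the Hilbert--Schmidt norm associated with the von Neumann trace \cite{Ati}. The map $x\mapsto T_x=T(x,\cdot)$ belongs to $L^2(X;\mathcal H)$, and $Tf(x)=\langle T_x,f\rangle$. We can equally integrate over $x\in X_0$ and $y\in\fund$. This shows that $L^2(X;\mathcal H)$ is a multiple of the representation $\mathcal H$, and that $P$, $\Pi$, $R$, $J$ and the elements of $G$ act on it by composition on the left.

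The operator $J=SR$ has such a kernel, since $S$ does and $R$ commutes with $\Gal$. By \eqref{eq:J}, so does $\Pi$. We can therefore define
\[
\rho_n=\|P^{n/2}\Pi\|_\Gal^2=\int s^n\diff\varpi(s),\qquad\Phi_n=\rho_n^{-1/2}P^{n/2}\Pi,
\]
where $\varpi$ is the spectral measure of the vector $\Pi\in L^2(X;\mathcal H)$ for $P$.

We now use amenability. The indicator functions of unions of translates of $\fund$ over F{\o}lner sets are almost invariant, so $P$ has norm $1$ on $\mathcal H$. Hence $1\in\supp\varpi$. Since the sequence $\rho_n$ is log-convex, it follows that
\begin{equation}\label{eq:rho}
\rho_n^{1/n}\to1,\qquad\frac{\rho_{n+1}}{\rho_n}\to1,\qquad\frac{\rho_{n-k}}{\rho_n}\le\frac{\rho_0}{\rho_k}\le Ce^{\kappa k/2}.
\end{equation}
The kernel of $\Phi_n$ is symmetric and $\|\Phi_n\|_\Gal=1$. So, if $f$ is supported in a compact set $\Omega$,
\begin{equation}\label{eq:Phif}
\Phi_nf=\int f(y)(\Phi_n)_y\diff m(y),\qquad\|\Phi_nf\|_2\le C_\Omega\|f\|_2 .
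\end{equation}

\begin{lemma}\label{lem:main_term}
Let $f\in\mathcal H$ be supported in a compact set $\Omega$. Then $|JP^nf|\le C_\Omega\rho_n\|f\|_2$ on $X_0$, and $\rho_n^{-1}JP^nf\to m(f)$ uniformly on compact sets.
\end{lemma}

\begin{proof}
Since $J=J\Pi$, we have
\[
JP^nf(x)=\rho_n\langle(J\Phi_n)_x,\Phi_nf\rangle .
\]
The first claim follows from \eqref{eq:Phif}, because $J$ maps $L^2$ sections to bounded sections.

For every $\varepsilon>0$ we have $\|\one_{[0,1-\varepsilon)}(P)\Phi_n\|_\Gal^2\le(1-\varepsilon)^n\rho_0/\rho_n\to0$. By Proposition~\ref{prop:mautner}, $\|g\Phi_n-\Phi_n\|_\Gal\to0$ uniformly for $g$ in compact sets. Integrating over $g$, we see that $\|(\Phi_n)_y-(\Phi_n)_{y'}\|$ tends to $0$ in $L^2_{\rm loc}(X_0\times X_0)$. Thus the vectors $\xi_n=\Phi_n\one_\fund$ satisfy
\[
\|(\Phi_n)_y-\xi_n\|\to0\ \text{ in }L^2_{\rm loc}(X_0),\qquad\|\xi_n\|\to1 .
\]
By \eqref{eq:Phif}, $\Phi_nf=m(f)\xi_n+o(1)$. Moreover, $R\Phi_n-\Phi_n=R(\Phi_n-S\Phi_n)$ tends to $0$. Therefore $(J\Phi_n)_x=(S\Phi_n)_x+o(1)=\xi_n+o(1)$, uniformly for $x$ in compact sets. This proves the second claim.
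\end{proof}

\subsection{A uniform ratio limit theorem}

For $n\ge n_0$, define the open and $\Gal$-invariant set
\[
W_{n_0,n}=\{x\in X_0:p(x)\notin\bad_j\text{ for all }j(n_0)\le j\le j(n)\}.
\]

\begin{proposition}\label{prop:ratio}
Let $\Omega\subset X_0$ be compact, and let $f$ be a Lipschitz function supported in $\Omega$. Then
\[
\lim_{n_0\to\infty}\ \limsup_{n\to\infty}\ \sup_{x\in\Omega\cap W_{n_0,n}}\big|\rho_n^{-1}P^nf(x)-m(f)\big|=0 .
\]
The same holds with $P^n(f\one_{W_{n_0,n}})$ in place of $P^nf$.
\end{proposition}

\begin{proof}
Let $x\in\Omega\cap W_{n_0,n}$. We start from the telescoping identity
\[
P^nf=P^{n_0}JP^{n-n_0}f+P^n(1-J)f+\sum_{k=n_0}^{n-1}P^k[P,J]P^{n-k-1}f .
\]
As a section with values in $\ell^2(\Gal)$, the function $(1-J)f$ has Lipschitz norm at most $C_\Omega\|f\|_{\Lip}$, and it is annihilated by $\Pi$. So Lemma~\ref{lem:pointwise} applies to the second term. With $i=n-k-1$, the $k$-th term of the sum, evaluated at $x$, equals
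\[
\rho_i\big\langle(P^k[P,J]\Phi_i)_x,\Phi_if\big\rangle .
\]
The section $[P,J]\Phi_i$ has bounded Lipschitz norm and is annihilated by $\Pi$. By Lemma~\ref{lem:pointwise}, \eqref{eq:rho} and \eqref{eq:Phif}, this term is $O_\Omega(e^{-\kappa k/2}\rho_n\|f\|_2)$. Hence
\begin{multline}\label{eq:approx}
|P^nf(x)-P^{n_0}JP^{n-n_0}f(x)|\\
\le C_\Omega\big(e^{-\kappa n_0/2}\rho_n\|f\|_2+e^{-\kappa n}\|f\|_{\Lip}\big).
\end{multline}
For fixed $n_0$, Lemma~\ref{lem:main_term} and \eqref{eq:rho} show that $\rho_n^{-1}P^{n_0}JP^{n-n_0}f\to m(f)$ uniformly on $\Omega$. This proves the first assertion.

For the second, we have to bound the probability of ending in one of the sets $\Omega_j=\Omega\cap p^{-1}(\bad_j)$, with $j(n_0)\le j\le j(n)$. The $2e^{-Aj}$-neighbourhood of $Y_j$ has measure at most $Ce^{(D-3A)j}\le Ce^{-2j}$. So there are functions $f_j\ge\one_{\Omega_j}$, supported in a fixed compact set, with $\|f_j\|_2\le C_\Omega e^{-j}$ and $\|f_j\|_{\Lip}\le C_\Omega e^{Aj}$. Let $n$ be so large that $\rho_{n-n_0}\le2\rho_n$. By \eqref{eq:approx} and the first part of Lemma~\ref{lem:main_term},
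\[
P^n\one_{\Omega_j}(x)\le C_\Omega\big(e^{-j}\rho_n+e^{Aj-\kappa n}\big),
\]
with $C_\Omega$ independent of $n_0$. We use this bound for $j\le\kappa n/2A$. For larger $j$, \eqref{eq:avoid} gives $P^n\one_{\Omega_j}(x)\le Ce^{-j}$. Summing over $j$,
\[
P^n\one_{\Omega\setminus W_{n_0,n}}(x)\le C_\Omega\big(e^{-j(n_0)}\rho_n+e^{-cn}\big).
\]
Since $e^{-cn}=o(\rho_n)$ by \eqref{eq:rho}, the second assertion follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:C}}

Let $x$ be Diophantine. If $A$ and $n_0$ are large enough, then $x\in W_{n_0,n}$ for all $n\ge n_0$. The sequence $\rho_n$ does not depend on $A$. Proposition~\ref{prop:ratio} gives the limit for Lipschitz $f$, and approximation from above and below extends it to $\mathscr C_c(X_0)$.

Suppose that $\Gal\simeq\Z^d$. We compute $\rho_n$ as in \cite{FR}. The characters $\chi_\omega$ of $\Gal$ are parametrised by the forms $\omega=\sum t_i\omega_i$, with $t\in\R^d/\Z^d$. Let $P_\omega$ and $\Pi_\omega$ denote $P$ and $\Pi$ acting on $L^2(X;\chi_\omega)$. By Parseval's identity,
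\[
\rho_n=\int_{\R^d/\Z^d}\operatorname{tr}(P_\omega^n\Pi_\omega)\diff t .
\]
The complementary series in $L^2(X;\chi_\omega)$ correspond to the eigenvalues $\lambda=1-\sigma^2$ in $(0,1)$ of the Laplacian of $M$ twisted by $\chi_\omega$. All eigenvalues are bounded away from $0$, except for the lowest one when $\omega$ is close to $0$. This eigenvalue is simple, and by \cite{KS} (see also \cite[\S3.5]{FR})
\[
\lambda_0(\omega)=\frac{4\pi^2}{\vol(M)}\|\omega\|_{L^2(M)}^2+O(|t|^3).
\]
Note that $\sigma(1-\sigma)=\lambda/2+O(\lambda^2)$. By Lemma~\ref{lem:restriction}, the corresponding eigenvalue of $P_\omega$ is
\[
\widehat\mu\big(\sigma(1-\sigma)\big)=1-\frac{2\pi^2b}{\vol(M)}\|\omega\|^2_{L^2(M)}+O(|t|^3),
\]
and the rest of the spectrum is uniformly bounded away from $1$. As $\varpi$ is finite, the rest contributes $O(e^{-cn})$ to $\rho_n$. Laplace's method now gives the stated asymptotics.\qed

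\subsection{Proof of Theorem~\ref{thm:A}}

Let $O\subset X_0$ be open, non-empty and relatively compact. Choose a non-zero Lipschitz function $f\ge0$ supported in $O$, and a finite symmetric generating set $\Sigma$ of $\Gal$ containing the identity. Let $\Omega$ be a compact set containing $\fund$ and the sets $sO$, for $s\in\Sigma$.

We apply the second part of Proposition~\ref{prop:ratio} to the translates of $f$ by $\Sigma$. If $n_0$ and then $n$ are large, the set $W=W_{n_0,n}$ has the following property: the $H$-orbit of every point of $\Omega\cap W$ meets $sO\cap W$, for every $s\in\Sigma$. Deck transformations commute with $H$ and preserve $W$. So an orbit which meets $\gamma\Omega\cap W$, for some $\gamma\in\Gal$, also meets
\[
\gamma sO\cap W\subset\gamma s\Omega\cap W .
\]
By induction on the word length of $\gamma$, every orbit which meets $W$ meets $O$.

Suppose now that $p(x)H$ is not compact. Then $u_j(p(x))<\infty$ for all $j$. By \eqref{eq:drift} and \eqref{eq:ulower},
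\[
\limsup_{k\to\infty}P^k\one_{X_0\setminus W}(x)\le C\sum_{j\ge j(n_0)}e^{-j},
\]
which is less than $1$ if $n_0$ is large. Hence $xH$ meets $W$, and therefore it meets $O$.\qed

\subsection{Proof of Theorem~\ref{thm:B}}

Let $\nu$ be an ergodic $H$-invariant Radon measure. There are countably many orbits which cover compact orbits. If $\nu$ charges one of them, it is proportional to the invariant measure on that orbit. We assume that it charges none. Then every $u_j\circ p$ is finite almost everywhere, and $\nu$ has full support by Theorem~\ref{thm:A}. Since $\mu$ is symmetric,
\begin{equation}\label{eq:symmetry}
\int f_1\,P^nf_2\diff\nu=\int f_2\,P^nf_1\diff\nu
\end{equation}
for all bounded Borel functions $f_1,f_2$ with compact support.

We first show that $\nu$-almost every point is Diophantine. Let $\Omega$ be a compact neighbourhood of $\overline\fund$. By Proposition~\ref{prop:ratio} and \eqref{eq:rho}, we can fix $n_0$ and $n$ so that $Z=\Omega\cap W_{n_0,n}$ has non-empty interior and
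\[
P^n\one_Z\ge c\rho_n\ge2\tau^n\qquad\text{on }Z .
\]
Let $u=u_j\circ p$ and $u^T=\min(u,T)$. By \eqref{eq:symmetry},
\[
\int_Z\big(P^n(\one_Zu^T)-u^T\,P^n\one_Z\big)\diff\nu=0 .
\]
Where $u>T$, the integrand is at most $0$. Where $u\le T$, it is at most $Ce^{Dj}-\tau^nu$, by \eqref{eq:drift}. Letting $T\to\infty$, we obtain
\[
\int_Zu_j\circ p\diff\nu\le C\tau^{-n}\nu(Z)\,e^{Dj}\qquad\text{for all }j .
\]
By \eqref{eq:ulower} and the Borel--Cantelli lemma, $e^{Aj}d(p(x),Y_j)\to\infty$ for almost every $x\in Z$. This property is $H$-invariant and $\nu(Z)>0$, so by ergodicity it holds almost everywhere. Consequently, for every compact set $\Omega'\subset X_0$,
\begin{equation}\label{eq:exhaust}
\lim_{n_0\to\infty}\ \sup_{n\ge n_0}\nu(\Omega'\setminus W_{n_0,n})=0 .
\end{equation}

Finally, let $f_1,f_2$ be Lipschitz functions with compact support. Apply \eqref{eq:symmetry} to $f_1\one_{W_{n_0,n}}$ and $f_2\one_{W_{n_0,n}}$, divide by $\rho_n$, and let first $n$ and then $n_0$ tend to infinity. Proposition~\ref{prop:ratio} and \eqref{eq:exhaust} give
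\[
\nu(f_1)\,m(f_2)=\nu(f_2)\,m(f_1).
\]
Thus $\nu$ is proportional to $m$.\qed

\begin{thebibliography}{MMO2}

\bibitem[Ati]{Ati} M.~F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem[BL]{BL} M.~Babillot and F.~Ledrappier, \emph{Geodesic paths and horocycle flow on Abelian covers}, in: Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

\bibitem[BFMS]{BFMS} U.~Bader, D.~Fisher, N.~Miller and M.~Stover, \emph{Arithmeticity, superrigidity, and totally geodesic submanifolds}, Ann. of Math. 193 (2021).

\bibitem[BO]{BO} Y.~Benoist and H.~Oh, \emph{Geodesic planes in geometrically finite acylindrical $3$-manifolds}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[BD]{BD} J.~Bourgain and C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis and A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).

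\bibitem[FLM]{FLM} J.~Farre, O.~Landesberg and Y.~Minsky, \emph{Minimizing laminations in regular covers, horospherical orbit closures, and circle-valued Lipschitz maps}, preprint (2023).

\bibitem[FR]{FR} L.~Flaminio and D.~Ravotti, \emph{Abelian covers of hyperbolic surfaces: equidistribution of spectra and infinite volume mixing asymptotics for horocycle flows}, preprint (2022).

\bibitem[GGW]{GGW} S.~Gan, S.~Guo and H.~Wang, \emph{A restricted projection problem for fractal sets in $\R^n$}, preprint (2022).

\bibitem[GJ]{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[JL]{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem[KS]{KS} A.~Katsuda and T.~Sunada, \emph{Homology and closed geodesics in a compact Riemann surface}, Amer. J. Math. 110 (1988).

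\bibitem[LL]{LL} O.~Landesberg and E.~Lindenstrauss, \emph{On Radon measures invariant under horospherical flows on geometrically infinite quotients}, Int. Math. Res. Not. (2022).

\bibitem[LO]{LO} M.~Lee and H.~Oh, \emph{Orbit closures of unipotent flows for hyperbolic manifolds with Fuchsian ends}, Geom. Topol. 28 (2024).

\bibitem[LM]{LM} E.~Lindenstrauss and A.~Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231 (2023).

\bibitem[LMW]{LMW} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, preprint (2022).

\bibitem[MR]{MR} C.~Maclachlan and A.~W. Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Grad. Texts in Math. 219, Springer, 2003.

\bibitem[MM]{MM} G.~Margulis and A.~Mohammadi, \emph{Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces}, Ergodic Theory Dynam. Systems 42 (2022).

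\bibitem[MMO1]{MMO1} C.~T. McMullen, A.~Mohammadi and H.~Oh, \emph{Geodesic planes in hyperbolic $3$-manifolds}, Invent. Math. 209 (2017).

\bibitem[MMO2]{MMO2} C.~T. McMullen, A.~Mohammadi and H.~Oh, \emph{Geodesic planes in the convex core of an acylindrical $3$-manifold}, Duke Math. J. 171 (2022).

\bibitem[MO]{MO} A.~Mohammadi and H.~Oh, \emph{Isolations of geodesic planes in the frame bundle of a hyperbolic $3$-manifold}, Compos. Math. 159 (2023).

\bibitem[Muk]{Muk} N.~Mukunda, \emph{Unitary representations of the Lorentz groups: reduction of the supplementary series under a noncompact subgroup}, J. Math. Phys. 9 (1968).

\bibitem[Nai]{Nai} M.~A. Naimark, \emph{Linear representations of the Lorentz group}, Pergamon Press, 1964.

\bibitem[OP]{OP} H.~Oh and W.~Pan, \emph{Local mixing and invariant measures for horospherical subgroups on Abelian covers}, Int. Math. Res. Not. (2019).

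\bibitem[Rat1]{Rat1} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Rat2]{Rat2} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).

\bibitem[Sar]{Sar} O.~Sarig, \emph{Invariant Radon measures for horocycle flows on Abelian covers}, Invent. Math. 157 (2004).

\bibitem[Sha]{Sha} N.~A. Shah, \emph{Closures of totally geodesic immersions in manifolds of constant negative curvature}, in: Group theory from a geometrical viewpoint (Trieste, 1990), World Scientific, 1991.

\bibitem[Sol]{Sol} O.~N. Solan, \emph{Critical exponent gap and leafwise dimension}, preprint (2024).

\bibitem[SV]{SV} B.~Speh and T.~N. Venkataramana, \emph{Discrete components of some complementary series}, Forum Math. 23 (2011).

\bibitem[Sul]{Sul} D.~Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

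\bibitem[Ven]{Ven} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).

\end{thebibliography}

\end{document}
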